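\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\title[Conformal and isometric embeddings]{An existence theorem for conformal and isometric embeddings in the presence of holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 53C18, 53C40}
\keywords{Conformally flat manifolds, isometric embeddings, flat bundles}

\begin{document}

\begin{abstract}
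We prove that the holonomy obstruction to a global conformal immersion into Euclidean space, or to a global isometric immersion into hyperbolic space, is removed by adding $Cn$ dimensions to the target. Here $n$ is the dimension of the manifold and $C$ is a universal constant. In particular, every conformally flat $n$-manifold has a smooth proper conformal embedding into a Euclidean space of dimension linear in $n$, and every complete hyperbolic $n$-manifold, of arbitrary topology, has a smooth proper isometric embedding into such a space.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the number of dimensions that it costs to pass from local to global immersions. A solution of the equations of Gauss, Codazzi and Ricci on a simply connected Riemannian manifold comes from an isometric immersion into a space form (see \cite{DT}). Similarly, a simply connected conformally flat $n$-manifold has a conformal immersion into the sphere $S^n$ \cite{KuiperConf}. Without simple connectivity both statements fail, because the local solutions have holonomy. One can then discard the local solutions and apply the theorem of Nash \cite{Nash56}. In the form given to it by G\"unther \cite{Gunther}, that theorem provides a smooth isometric embedding in dimension $\max\{n(n+5)/2,\,n(n+3)/2+5\}$.

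Quadratic growth is unavoidable for general metrics. How far below it one can go for special ones is an old problem; we refer to Gromov \cite{PDR,GromovNash} for background. For the hyperbolic space $\HH^n$ itself a linear number of dimensions is enough. Building on the construction of Blanu\v sa \cite{Blanusa}, Henke \cite{Henke} immersed $\HH^n$ in $\R^{4n-3}$, and Henke and Nettekoven \cite{HN} embedded it properly in $\R^{6n-6}$. Recently Guimar\~aes \cite{Guimaraes} immersed it in $\R^{2n}$. These constructions use a global warped product decomposition, which does not pass to general quotients. For arbitrary conformally flat manifolds, and for arbitrary hyperbolic manifolds, we know of no published bound that is less than quadratic in $n$.

Our central result, Theorem~\ref{thm:main}, says that holonomy never costs more than $Cn$ dimensions, with $C$ a universal constant. Its hypothesis is that the metric be induced by a section of a flat Lorentzian vector bundle, taking values either in the hyperboloid or in the light cone. The manifold need not be compact, complete or of bounded geometry, and the cost does not depend on the rank of the bundle. Three consequences are drawn in Section~\ref{sec:appl}. First, every conformally flat $n$-manifold has a smooth proper conformal embedding into a Euclidean space of dimension $O(n)$. Second, an $n$-manifold carrying a solution of the Gauss, Codazzi and Ricci equations of $\HH^N$ embeds isometrically in $\HH^{N+O(n)}$, whatever its fundamental group. Third, every $n$-manifold of constant curvature embeds isometrically in a Euclidean space of dimension $O(n)$, and it does so properly if it is complete. In the three cases the linear order is the right one (Remark~\ref{rem:sharp}). We do not try to optimize $C$, and our embeddings are $C^\infty$ but not real analytic.

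The equations to be solved are highly overdetermined in these dimensions, so the perturbation theory of Nash is not available. Instead, we start from a $C^1$ isometric embedding $F$, given by the Nash--Kuiper theorem, and keep only its values at a fine net of points. We interpolate these values with weights that solve a regularized moving least squares problem (cf.\ \cite{LS}). An exact identity then shows that the metric defect of the interpolating map consists of $O(n)$ terms of an elementary type, together with the tensor induced by a very small section of the flat bundle. That section is moved, one coordinate at a time, into a trivial bundle. The transitions occur along hypersurfaces in general position, so at most $n$ of them are under way at any point; the connectivity of a complex of orthonormal frames, like the one studied by Vogtmann \cite{Vogtmann}, allows us to reuse the same dimensions for all of them. Finally, all cutoff functions are taken to be functions of the interpolating map itself, which is therefore found as a fixed point. This is what permits us to subtract exactly the errors that the cutoffs produce.

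\section{Notations and terminology}

\subsection*{Realizable tensors}
Manifolds are connected and have no boundary, and smooth means $C^\infty$. Products of $1$-forms are symmetric products. We write $\dd w^2=(\dd w)^2$ and, for $W:M\to\R^k$, we write $|\dd W|^2=\sum_j\dd W_j^2$. A symmetric $2$-tensor is called {\em $k$-realizable\/} if it equals $|\dd W|^2$ for some smooth $W:M\to\R^k$. Realizability is preserved by pull-backs, and the dimensions add when tensors are added. The symbol $O(n)$ denotes a number bounded by a universal constant times $n$.

\subsection*{Two classical theorems}
We use the smooth embedding theorem \cite{Nash56} (see also \cite{Gunther}) only for surfaces.
\begin{itemize}
\item[(N)] There is an integer $k_0$ such that every smooth Riemannian metric on an open subset of $\R^2$ is $k_0$-realizable.
\end{itemize}
We also use the $C^1$ theorem \cite{Nash54,Kuiper}; see \cite[\S2.4.9]{PDR}.
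\begin{itemize}
\item[(NK)] Let $(M,g)$ be a Riemannian $n$-manifold, let $U\subset\R^K$ be open with $K\ge2n+1$, and let $F^0:M\to U$ be a smooth proper map such that $g-|\dd F^0|^2$ is positive definite. Then for every continuous $\epsilon:M\to(0,\infty)$ there is a proper $C^1$ isometric embedding $F:M\to U$ with $|F-F^0|<\epsilon$.
\end{itemize}

\subsection*{Flat Lorentzian bundles}
By a {\em flat Lorentzian bundle\/} of rank $N+1$ we mean a vector bundle $E$ with a flat connection, denoted by $\dd$, and a parallel inner product $\langle\cdot,\cdot\rangle$ of signature $(N,1)$. Fibers over nearby points are identified by parallel transport.

\begin{defin}\label{def:dev}
Let $\kappa\in\{0,1\}$. A {\em development of type $(N,\kappa)$\/} of a Riemannian manifold $(M,g)$ is a nowhere vanishing smooth section $\phi$ of a flat Lorentzian bundle of rank $N+1$ over $M$ such that:
\[\langle\phi,\phi\rangle=-\kappa,\qquad\langle\dd\phi,\dd\phi\rangle=g.\]
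\end{defin}

\subsection*{Tame functions}
A smooth function $\rho\ge0$ is called {\em tame\/} if $\rho^{1+\ii}=\rho e^{\ii\log\rho}$, extended by zero, is smooth. The function equal to $e^{-1/t}$ for $t>0$ and to zero otherwise is tame. Tameness is preserved by products, by division by positive smooth functions and by composition with smooth maps on the right. Hence the usual bump and plateau functions can be chosen to be tame.

\section{Some realizable tensors}\label{sec:tensors}

The following elementary lemma, a variant of the twist of \cite{Nash54}, is used for all the errors produced by cutoff functions. Its point is that it exchanges a negative term that depends on $q$ for one that does not.

\begin{lem}\label{lem:twist}
Let $\rho\ge0$ be a smooth function and let $\zeta$ be a smooth complex function with $|\zeta|=\rho$. Set:
\[\omega=|\dd\zeta|^2-\dd\rho^2,\qquad\Theta=5|\dd\zeta|^2+9\,\dd\rho^2.\]
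If $q$ is a smooth function with $|q|\le1$, defined near $\supp\rho$, then:
\[\dd(\rho q)^2-q^2\omega=|\dd W|^2-\Theta,\]
where $W$ is a smooth map into $\R^5$ that vanishes wherever $\rho$ does and has first coordinate $\rho q/\sqrt2$.
\end{lem}
\begin{proof}
For $|t|\le1$ set $f(t)=(5-t^2)^{1/2}$ and $R(t)=(9+\frac32t^2)^{1/2}$. Since $f'^2+R'^2\le\frac14+\frac3{14}<\frac12$, there is a smooth plane curve $k(t)$ with $|k|=R$ and $|k'|^2+f'^2=\frac12$; its polar angle is found by integration. We have $|k|^2+f^2=14+\frac12t^2$. Therefore the map $W'=\big(\rho k(q),\zeta f(q)\big)$, extended by zero, satisfies:
\begin{align*}
|\dd W'|^2&=\big(14+\tfrac12q^2\big)\dd\rho^2+\rho q\,\dd\rho\,\dd q+\tfrac12\rho^2\dd q^2+(5-q^2)\,\omega\\
&=\tfrac12\,\dd(\rho q)^2-q^2\omega+\Theta.
\end{align*}
Take $W=(\rho q/\sqrt2,W')$.
\end{proof}

If $\rho$ and $\zeta$ are multiplied by a smooth function $a\ge0$, then $\omega$ is multiplied by $a^2$. If $\rho$ is tame and $\zeta=\rho^{1+\ii}$, then $\omega=\dd\rho^2$ and $\Theta=19\,\dd\rho^2$.

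From now on we fix $n\ge1$ and we set:
\[K=3n+3,\qquad m=K+n+1,\qquad U=(0,2)\times\R^{K-1}.\]
The coordinates of $U$ are denoted by $y_0,\dots,y_{K-1}$.

\begin{lem}\label{lem:planes}
For $l=1,\dots,K-1$ let $\Theta_l$ be a smooth symmetric tensor on $U$ that involves only the variables $y_0$, $y_l$ and satisfies $\Theta_l\le\frac1K(\dd y_0^2+\dd y_l^2)$. Then $|\dd y|^2-\sum_l\Theta_l$ is $O(n)$-realizable.
\end{lem}
\begin{proof}
Apply (N) to each of the metrics $\frac1{K-1}\dd y_0^2+\dd y_l^2-\Theta_l$.
\end{proof}

We now construct a fine system of bump functions on $U$ whose differentials can be subtracted from the Euclidean metric. It is based on the shifted cubical grids that are familiar from dimension theory (see, for instance, \cite{Ostrand}).

Fix a tame function $\chi:\R\to[0,1]$ that has support in $(\frac12,2)$ and equals $1$ on $[2^{-1/2},2^{1/2}]$. Fix also a smooth $1$-periodic function $\vartheta:\R\to[0,\frac\pi2]$ that equals $\frac\pi2$ near $\Z$, has support in $\Z+(-\frac1{2m},\frac1{2m})$, and is such that $\sin\vartheta$ and $\cos\vartheta$ are tame. One may take for $\vartheta$ the argument of $B+\ii A$, with $A$ and $B$ suitable tame periodic functions without common zeros.

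Let $\delta:(0,2]\to(0,\infty)$ be smooth, with $|\delta'|\le\frac12$. For $h\in2^\Z$ and $0\le j<m$ set:
\[\sigma_{h,j}(y)=\chi\Big(\frac{\delta(y_0)}h\Big)\prod_{l=0}^{K-1}\cos\vartheta\Big(\frac{y_l}h-\frac jm\Big).\]
The hyperplanes $y_l\in h(\Z+\frac jm)$ cut $\R^K$ into open cubes. The intersection $Q$ of such a cube with $\{y\in U:\frac h2<\delta(y_0)<2h\}$ is called a {\em cell}. Its {\em size\/} is $h_Q=h$, and its {\em type\/} is the pair formed by $j$ and the parity of $\log_2h$. We let $\sigma_Q$ be equal to $\sigma_{h,j}$ on $Q$ and to zero elsewhere. It is a tame function on $U$ with support in $Q$. The following properties hold, with constants that depend only on $n$.
\begin{itemize}
\item[(C1)] There are $2m$ types, and distinct cells of the same type are disjoint.
\item[(C2)] Each cell meets a bounded number of cells, and $h_Q|\dd\sigma_Q|$ is bounded.
\item[(C3)] For each $y\in U$ there are $n+1$ cells $Q$ with $\sigma_Q(y)=1$.
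\end{itemize}
The first two are clear. For (C3), choose $h$ with $\chi(\delta(y_0)/h)=1$. For each $l$ there is at most one $j$ with $\vartheta(y_l/h-j/m)\ne0$, and this leaves at least $m-K=n+1$ values of $j$.

For each type $\gamma$ we set $r_\gamma=\sum h_Q\sigma_Q$, the sum being over the cells of type $\gamma$. It is a tame function.

\begin{lem}\label{lem:cells}
There is $\epsilon_0>0$, depending only on $n$, such that the tensor $|\dd y|^2-\epsilon\sum_\gamma\dd r_\gamma^2$ is $O(n)$-realizable on $U$ for all $\epsilon\in(0,\epsilon_0]$.
\end{lem}
\begin{proof}
Fix $h$ and $j$. Write $a=h\chi(\delta(y_0)/h)$, $\vartheta_l=\vartheta(y_l/h-j/m)$ and $q_l=\prod_{l'<l}\cos\vartheta_{l'}$, so that $aq_K=h\sigma_{h,j}$. Then:
\[\dd(aq_l)^2-\dd(aq_{l+1})^2=\dd(aq_l\sin\vartheta_l)^2-q_l^2a^2\dd\vartheta_l^2.\]
Take $\rho=a\sin\vartheta_l$ and $\zeta=a(\sin\vartheta_l)^{1+\ii}(1+\cos\vartheta_l)^{-\ii}$. The argument of $\zeta$ is $\log\tan(\vartheta_l/2)$, so $\omega=a^2\dd\vartheta_l^2$. By Lemma~\ref{lem:twist}, the righthand side above equals $|\dd W_{h,j,l}|^2-\Theta_{h,j,l}$. Here $\Theta_{h,j,l}$ involves only $y_0$, $y_l$ and is bounded in terms of $n$.

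For fixed $l$ and fixed parity of $\log_2h$, the maps $W_{h,j,l}$ have disjoint supports, so they can be added to give a single map into $\R^5$. Summing the identities over $l$, $h$ and $j$ we get:
\[-\sum_\gamma\dd r_\gamma^2=|\dd W|^2-\sum_{l=1}^{K-1}\Theta_l,\]
where $W:U\to\R^{10K}$ and each $\Theta_l$ involves only $y_0$, $y_l$ and is bounded in terms of $n$. The terms $\dd a^2$ and $\Theta_{h,j,0}$ have been included in $\Theta_1$. Now multiply by $\epsilon$ and apply Lemma~\ref{lem:planes}.
\end{proof}

\section{Transferring a flat bundle into a trivial bundle}\label{sec:transfer}

In this section $E$ is a flat Lorentzian bundle of rank $N+1$ over an $n$-manifold $M$, and $k=N+4n+2$. The numbers $1,\dots,3n+1$ are called {\em colors}.

\begin{defin}
A {\em gate\/} consists of a compact domain $D\subset M$ with smooth boundary, a color $c$, a parallel spacelike unit section $e$ of $E$ defined near $D$, and a unit vector $\nu\in\R^k$. The hypersurface $\partial D$ is the {\em wall\/} of the gate. A {\em state\/} of the gate is a pair $(\alpha,\beta)\in[0,1]^2$. In that state the gate acts on $E_x\oplus\R^k$ by:
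\begin{equation}\label{eq:gate}
(z,Y)\longmapsto\big(z-(1-\alpha)qe,\;Y+\beta q\nu\big),\qquad q=\langle z,e\rangle.
\end{equation}
A state is {\em admissible at $x$\/} if either $x\notin D$ and the state is $(1,0)$, or $x$ is in the interior of $D$ and the state is $(0,1)$, or $x\in\partial D$.
\end{defin}

In the state $(1,0)$ the gate acts as the identity, and $e$ need not be defined at $x$. Let $(D_j,c_j,e_j,\nu_j)$, $j=1,2,\dots$, be a locally finite sequence of gates. Given $z\in E_x$ and states admissible at $x$, we apply the gates in order, starting with $(z_0,Y_0)=(z,0)$. We denote by $(z_j,Y_j)$ the result of the first $j$ gates and by $(z_\infty,Y_\infty)$ the final result, and we set $q_j=\langle z_{j-1},e_j\rangle$.

\begin{prop}\label{prop:gates}
There is a locally finite sequence of gates, whose walls have normal crossings, with the following properties.
\begin{itemize}
\item[(a)] Walls of the same color are disjoint.
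\item[(b)] If $x\in D_j$, then $\nu_j\cdot Y_{j-1}=0$ for all $z\in E_x$ and all states admissible at $x$.
\item[(c)] For all $x$ and all states admissible at $x$, the linear map $z\mapsto z_\infty$ has rank at most one.
\end{itemize}
\end{prop}
\begin{proof}
Cover $M$ by compact sets $Z_i\subset O_i$, where the $O_i$ form a locally finite family of relatively compact open sets on which $E$ has parallel orthonormal frames. We proceed in stages. To each $i$ correspond $N$ consecutive stages, one for each spacelike vector $e$ of the frame on $O_i$. In such a stage we append finitely many gates, all with this section $e$, whose domains lie in $O_i$ and have interiors covering $Z_i$. At a point of $Z_i$ these $N$ stages project $E_x$ onto a line, so (c) will hold.

Consider one stage. For $x\in M$, let $V(x)\subset\R^k$ be the span of all vectors $Y$ produced by the gates of the earlier stages, as $z$ ranges over $E_x$ and the states range over those admissible at $x$. We claim that:
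\begin{equation}\label{eq:dimV}
\dim V(x)\le N+1+2n.
\end{equation}
Indeed, let $A_1,\dots,A_J$ be the maps \eqref{eq:gate} for an admissible choice of states, and let $A^0_1,\dots,A^0_J$ be those for one fixed admissible choice. Then:
\[A_J\cdots A_1-A^0_J\cdots A^0_1=\sum_jA^0_J\cdots A^0_{j+1}(A_j-A^0_j)A_{j-1}\cdots A_1.\]
The map $A_j-A_j^0$ vanishes unless $x\in\partial D_j$, which happens for at most $n$ indices, and its image lies in the plane spanned by $(e_j,0)$ and $(0,\nu_j)$. This proves \eqref{eq:dimV}.

Let $\mathcal X(x)$ be the following simplicial complex. Its vertices are the pairs $(\nu,c)$, where $\nu$ is a unit vector orthogonal to $V(x)$ and $c$ is not the color of an earlier wall through $x$. A finite set of vertices is a simplex if its vectors are orthogonal and its colors are distinct. At least $2n+1$ dimensions and $2n+1$ colors are available, so $\mathcal X(x)$ is $(n-1)$-connected by Lemma~\ref{lem:frames} below.

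Triangulate a compact neighborhood $P\subset O_i$ of $Z_i$ in such a way that the earlier walls meet $P$ in subcomplexes. Then $\mathcal X(x)$ is constant on each open simplex. When $x$ passes to a face, the set of admissible states can only grow, so $\mathcal X(x)$ passes to a subcomplex. By induction on the skeleta we obtain a continuous map $\psi$ from $P$ to the union of these complexes such that $\psi(x)\in\mathcal X(x)$ for all $x$. Its image lies in a finite subcomplex.

For a vertex $v=(\nu,c)$ of that subcomplex, let $G_v$ be the set of interior points $x$ of $P$ at which the barycentric coordinate of $v$ in $\psi(x)$ is positive. The sets $G_v$ are open and cover $Z_i$. If $x\in G_v$, then $v\in\mathcal X(x)$. If $G_v$ meets $G_{v'}$ and $v\ne v'$, then $v$ and $v'$ have orthogonal vectors and distinct colors. By Sard's theorem we can choose compact smooth domains $D_v\subset G_v$ whose interiors cover $Z_i$ and whose boundaries, together with the earlier walls, have normal crossings. Append the gates $(D_v,c,e,\nu)$, in any order.

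Property (a) is clearly preserved. For $x\in D_v$, the vector $Y$ that enters the gate $v$ is the sum of an element of $V(x)$ and of multiples of the vectors of other vertices $v'$ with $x\in D_{v'}$. Hence (b) is preserved as well.
\end{proof}

The next lemma is a colored variant of a connectivity theorem of Vogtmann \cite{Vogtmann}. We prove it by the standard link argument (see \cite{HV}).

\begin{lem}\label{lem:frames}
Let $V$ be a Euclidean space and $S$ a finite set. Let $\mathcal X$ be the complex whose simplices are the finite sets of pairs $(\nu,c)\in V\times S$ with orthonormal vectors $\nu$ and distinct $c$. If $d\ge-1$ and $\min\{\dim V,|S|\}\ge2d+3$, then $\mathcal X$ is $d$-connected.
\end{lem}
\begin{proof}
For $d=-1$ the assertion is that $\mathcal X$ is nonempty. We use induction on $d$. Let $\mathcal Y$ be the closed star of a vertex $v_0$; it is contractible. If $\sigma$ is a $p$-simplex with no vertex in $\mathcal Y$, let $L_\sigma$ be the intersection of its link with $\mathcal Y$. The vertices of $L_\sigma$ are those adjacent to $v_0$ and to all the vertices of $\sigma$. Thus $L_\sigma$ is a complex of the same kind, with $\dim V$ and $|S|$ lowered by at most $p+2$. Since $2d+1-p\ge2(d-p-1)+3$, it is $(d-p-1)$-connected (this is no condition if $p>d$). Hence the join $\partial\sigma*L_\sigma$ is $(d-1)$-connected. The complex $\mathcal X$ is obtained from $\mathcal Y$ by attaching the contractible complexes $\sigma*L_\sigma$ along $\partial\sigma*L_\sigma$, in order of increasing $p$. So the pair $(\mathcal X,\mathcal Y)$ is $d$-connected.
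\end{proof}

We now let the states vary smoothly. Fix a smooth curve $\mathbf p=(\alpha,\beta,\rho):\R\to S^2$ with nonnegative coordinates, equal to $(1,0,0)$ on $(-\infty,-1]$ and to $(0,1,0)$ on $[1,\infty)$, with $\rho>0$ and $\mathbf p'\ne0$ on $(-1,1)$. We require that $\beta=0$ and $\rho=e^{-1/(1+t)}$ just after $t=-1$, and that $\alpha=0$ and $\rho=e^{-1/(1-t)}$ just before $t=1$. Let $\psi$ be a primitive of $|\mathbf p'|/\rho$ on $(-1,1)$. Near each endpoint, $\psi$ differs by a constant from $\pm\log\big(\rho/(1+\sqrt{1-\rho^2})\big)$. Therefore $\zeta=\rho e^{\ii\psi}$, extended by zero, is smooth on $\R$, and:
\begin{equation}\label{eq:zeta}
|\zeta|=\rho,\qquad|\dd\zeta|^2-\dd\rho^2=|\dd\mathbf p|^2.
\end{equation}

Each $x\in M$ has a small ball $G_x$ around it that meets only the walls through $x$, and on which $e_j$ is defined whenever $x\in D_j$. Choose a locally finite cover of $M$ by compact sets $G'$, each contained in one of these balls $G_x$. Choose closed collars $\partial D_j\times[-2,2]$ of the walls, with the second coordinate increasing towards the interior of $D_j$. We take them locally finite, inside the domains of the $e_j$, and disjoint when they have the same color. We also take them so thin that the collar of $\partial D_j$ misses each $G'$ whose ball $G_x$ misses $\partial D_j$. For each color $c$, let $\ell_c:M\to\R$ be a smooth function that equals the second coordinate on all the collars of color $c$.

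For $x\in M$ and $s\in\R^{3n+1}$ satisfying:
\begin{equation}\label{eq:control}
|s_c-\ell_c(x)|<\tfrac12\quad\text{for all }c,
\end{equation}
we put the gate $j$ in the state $\big(\alpha(s_{c_j}),\beta(s_{c_j})\big)$ if $x$ is in its collar, and in its unique admissible state otherwise. These states depend smoothly on $(x,s)$. The states at a point of $G'$ are admissible at the center of the corresponding ball. So (c) still holds, and (b) holds on the union of $D_j$ with its collar.

Define $q^c$ to be $q_j$ on the open collar of each wall $\partial D_j$ of color $c$, and to be zero outside the closed collars of color $c$. By \eqref{eq:control}, $\rho(s_c)$ vanishes near the boundaries of these collars. From \eqref{eq:gate} and (b) we obtain:
\begin{equation}\label{eq:isom}
\langle z,z\rangle=\langle z_\infty,z_\infty\rangle+|Y_\infty|^2+\sum_c\big(\rho(s_c)q^c\big)^2.
\end{equation}
Since $\langle\cdot,\cdot\rangle$ is nondegenerate, the linear map $z\mapsto\big(z_\infty,Y_\infty,(\rho(s_c)q^c)_c\big)$ is injective. It follows from \eqref{eq:isom} that $z_\infty\ne0$ whenever $z\ne0$ and $\langle z,z\rangle\le0$.

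\begin{lem}\label{lem:transfer}
Let $s:M\to\R^{3n+1}$ be a smooth map satisfying \eqref{eq:control}, and let $z$ be a smooth section of $E$ with $z_\infty=0$. Then:
\[\langle\dd z,\dd z\rangle=|\dd Y_\infty|^2+\sum_c\Big[\dd\big(\rho(s_c)q^c\big)^2-(q^c)^2\big|\dd\big(\mathbf p(s_c)\big)\big|^2\Big].\]
\end{lem}
\begin{proof}
The section $e_j$ is parallel, and $\nu_j\cdot Y_{j-1}$ vanishes identically near the closure of the set where the gate $j$ acts nontrivially. Hence that gate decreases $\langle\dd z,\dd z\rangle+|\dd Y|^2$ by $\dd q_j^2-\dd(\alpha q_j)^2-\dd(\beta q_j)^2$. This vanishes outside the collar. Inside the collar it equals $\dd(\rho q_j)^2-q_j^2|\dd\mathbf p|^2$, because $|\mathbf p|=1$. Now sum over $j$.
\end{proof}

\section{Existence of embeddings}\label{sec:main}

\begin{teo}\label{thm:main}
There is a universal constant $C$ with the following property. Let $(M,g)$ be a Riemannian $n$-manifold that has a development of type $(N,\kappa)$. Then there exist a smooth embedding $X:M\to\R^{N+Cn}$ and a smooth function $\mu:M\to(\frac34,\frac54)$ such that:
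\begin{equation}\label{eq:main}
g=\mu^2|\dd X|^2+\kappa\,\frac{\dd\mu^2}{\mu^2}.
\end{equation}
If $g$ is complete, then $X$ can be chosen to be proper.
\end{teo}

The proof occupies the rest of the section. We denote the development by $\phi$ and its bundle by $E$, and we fix the gates and the functions $\ell_c$ of Section~\ref{sec:transfer}. For $(x,s)$ as in \eqref{eq:control}, the map $z\mapsto z_\infty$ has rank at most one and does not annihilate $\phi(x)$. So there is a linear functional $\Lambda$ on $E_x$, depending smoothly on $(x,s)$, such that:
\[\Lambda(\phi)=1,\qquad\Lambda(z)=0\iff z_\infty=0.\]

\subsection*{The initial map}
Choose a smooth $\tau:M\to(0,1]$ such that $|\dd\tau|\le\frac14$ and $\{\tau\ge t\}$ is compact for all $t>0$; a suitable decreasing function of an exhaustion function will do. If $g$ is complete, let $f:M\to\R$ be smooth and proper with $|\dd f|\le\frac14$. Otherwise let $f=0$.

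We say that a positive smooth function on $(0,2]$ is {\em small\/} if it and the absolute value of its derivative lie below a positive continuous function, which is determined by the data chosen before. Small functions exist: integrate from $0$ a sufficiently small positive function.

For a small function $b$, the map
\[F^0=\big(\tau,\,b(\tau)\ell_1,\dots,b(\tau)\ell_{3n+1},\,f\big):M\longrightarrow U\]
satisfies the hypotheses of (NK). We obtain a proper $C^1$ isometric embedding $F:M\to U$, as close to $F^0$ as we wish. For $y\in U$ set $s_c(y)=y_c/b(y_0)$. We take $F$ so close to $F^0$ that $|F-F^0|<\tau/2$ and $|s_c(F(x))-\ell_c(x)|<\frac14$ for all $x$ and $c$.

Next, choose a small function $a$ such that, for every color $c$, the tensor
\begin{equation}\label{eq:Thetac}
\Theta_c=5\big|\dd\big(a(y_0)\zeta(s_c)\big)\big|^2+9\,\dd\big(a(y_0)\rho(s_c)\big)^2
\end{equation}
satisfies $\Theta_c\le\frac1{3K}(\dd y_0^2+\dd y_c^2)$ on $U$.

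Two choices remain: first a number $\eta\in(0,1)$, which will depend only on $n$, and then a small function $\delta$, which determines the cells of Section~\ref{sec:tensors}. Below, $C_1,C_2,\dots$ are positive constants that depend only on $n$. The symbol $o(1)$ stands for a quantity that can be made smaller than any prescribed positive continuous function of $x\in M$ by taking $\delta$ small. Set:
\[\delta_x=\delta\big(F_0(x)\big),\qquad B_x=\{y:|y-F(x)|\le\delta_x\}.\]
For small $\delta$ we have $B_x\subset U$, and $s=s(y)$ satisfies \eqref{eq:control} for all $y\in B_x$. A cell $Q$ that meets $B_x$ has $\delta_x/4\le h_Q\le4\delta_x$.

\subsection*{The nodes}
We consider only the cells that meet some ball $B_x$. Enumerate them. For each cell $Q$ in turn, pick $x_Q$ such that $Q$ meets $B_{x_Q}$, and then pick a {\em node\/} $p_Q\in M$ within distance $h_Q$ of $x_Q$. We require that $F_Q=F(p_Q)$ be at distance at least $h_Q/C_1$ from the affine span of any set of at most $n$ points $F_{Q'}$, where the $Q'$ are earlier cells that meet $Q$. This is possible. By (C2), the number of these affine subspaces is bounded in terms of $n$; they have dimension at most $n-1$; and the image under $F$ of the ball of radius $h_Q$ about $x_Q$ is within Hausdorff distance $o(1)h_Q$ of a flat $n$-disc of radius $h_Q$.

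Suppose that $Q$ meets $B_x$. Since $F$ is a proper $C^1$ isometric embedding into $U$ and $\delta$ is small, the distance from $x$ to $p_Q$ is at most $C_2\delta_x$. Let $\phi_Q$ be the parallel section near $p_Q$ with value $\phi(p_Q)$ at $p_Q$. Set:
\[\xi_Q=\frac{\phi_Q-\phi(x)}{\delta_x}\in E_x,\qquad\xi'_Q=\frac{\exp_x^{-1}(p_Q)}{\delta_x}\in T_xM.\]
Then $|\xi_Q'|\le C_2$ and:
\begin{equation}\label{eq:taylor}
\xi_Q=\dd\phi(\xi'_Q)+o(1),\qquad\frac{F_Q-F(x)}{\delta_x}=\dd F(\xi'_Q)+o(1).
\end{equation}
For two such cells define the constant:
\[G_{QQ'}=\tfrac12\big(\langle\phi_Q-\phi_{Q'},\phi_Q-\phi_{Q'}\rangle-|F_Q-F_{Q'}|^2\big).\]
Both $\phi$ and $F$ induce the metric $g$, so \eqref{eq:taylor} gives $G_{QQ'}=o(1)\delta_x^2$.

\subsection*{The weights}
Let $x\in M$ and $y\in B_x$. In what follows, sums run over the cells that contain $y$; there are at most $2m$ of them. The functional $\Lambda$ is evaluated at $(x,s(y))$. Consider the following linear system for numbers $T_Q$, $\lambda$ and a vector $z\in E_x$:
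\begin{gather}
\label{eq:sys1}\phi(x)=z+\sum_QT_Q\phi_Q,\qquad\Lambda(z)=0,\\
\label{eq:sys2}T_Q=\frac{\sigma_Q(y)^2}{\eta h_Q^2}\,w_Q,\quad\text{where}\quad
w_Q=\langle\phi_Q,z\rangle+\lambda-\frac12\sum_{Q'}G_{QQ'}T_{Q'}.
\end{gather}
We write $\mu=\sum_QT_Q$ and $v_Q=w_Q/(\eta h_Q^2)$.

\begin{lem}\label{lem:fixed}
If $\eta$ is small enough in terms of $n$ and $\delta$ is small, then there is a smooth map $y:M\to U$, with $y(x)\in B_x$, and there is a smooth solution of \eqref{eq:sys1}, \eqref{eq:sys2} along it, such that:
\begin{equation}\label{eq:fixed}
\mu\,y=\sum_QT_QF_Q.
\end{equation}
Moreover, $\mu=1+o(1)$, $z=o(1)$ and $|v_Q|\le C_3$, with $C_3$ independent of $\eta$.
\end{lem}
\begin{proof}
Fix $x$ and let $y$ vary in $B_x$. In this proof, bounds and $o(1)$ estimates for functions of $y$ are meant to include the first derivatives with respect to $y/\delta_x$. For the coefficients below such bounds follow from (C2), since only $\sigma_Q$ and $\Lambda$ depend on $y$, and the derivative of $\Lambda$ with respect to $y/\delta_x$ is $o(1)$.

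Let $\pi(\xi)=\xi-\Lambda(\xi)\phi$. Equations \eqref{eq:sys1} are equivalent to:
\begin{equation}\label{eq:z}
z=-\delta_x\sum_QT_Q\pi(\xi_Q),\qquad\sum_Q\big(1+\delta_x\Lambda(\xi_Q)\big)T_Q=1.
\end{equation}
We have $\langle\dd\phi,\phi\rangle=0$, so \eqref{eq:taylor} gives $\langle\xi_Q,\pi(\xi_{Q'})\rangle=g(\xi'_Q,\xi'_{Q'})+o(1)$. Introduce new unknowns $\theta_0\in\R$ and $\theta\in T_xM$ by:
\[\lambda=\eta\delta_x^2\theta_0-\langle\phi,z\rangle,\qquad\eta\theta=-\sum_QT_Q\xi'_Q.\]
Then:
\begin{equation}\label{eq:w}
\frac{w_Q}{\eta\delta_x^2}=\theta_0+g(\xi'_Q,\theta)+\sum_{Q'}o(1)\,T_{Q'}.
\end{equation}
Put $\tilde\sigma_Q=\delta_x\sigma_Q/h_Q$ and $u_Q=\tilde\sigma_Qw_Q/(\eta\delta_x^2)$, so that $T_Q=\tilde\sigma_Qu_Q$. The system becomes:
\begin{equation}\label{eq:scaled}
\begin{gathered}
u_Q=\tilde\sigma_Q\big(\theta_0+g(\xi'_Q,\theta)\big)+\sum_{Q'}o(1)\,\tilde\sigma_Q\tilde\sigma_{Q'}u_{Q'},\\
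\sum_Q\big(1+o(1)\big)\tilde\sigma_Qu_Q=1,\qquad\sum_Q\tilde\sigma_Qu_Q\xi'_Q+\eta\theta=0.
\end{gathered}
\end{equation}
We index the unknowns $u_Q$ by the $2m$ types, imposing the equation $u=0$ for a type that has no cell containing $y$. Since $\supp\sigma_Q\subset Q$, the coefficients are then smooth functions of $y$.

If we drop the terms $o(1)$ and eliminate the $u_Q$, we are left with $A(\theta_0,\theta)=(1,0)$, where $A$ is the symmetric operator associated with the quadratic form:
\[\sum_Q\tilde\sigma_Q^2\big(\theta_0+g(\xi'_Q,\theta)\big)^2+\eta|\theta|^2.\]
By (C3), there are $n+1$ cells with $\tilde\sigma_Q\ge\frac14$. By the choice of the nodes and by \eqref{eq:taylor}, their vectors $\xi'_Q$ are the vertices of a simplex whose volume is bounded below in terms of $n$. Hence $A\ge1/C_4$, independently of $\eta$. It follows that, for small $\delta$, the system \eqref{eq:scaled} has a unique solution, and that this solution is bounded, together with its first derivatives, by a constant $C_5$. The estimates for $\mu$, $z$ and $v_Q$ now follow from \eqref{eq:z} and \eqref{eq:w}.

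Set $\Phi(x,y)=\mu^{-1}\sum_QT_QF_Q$. By \eqref{eq:taylor}:
\[\frac{\Phi(x,y)-F(x)}{\delta_x}=-\eta\,\dd F(\theta)+o(1).\]
If $\eta C_5\le\frac14$, then $\Phi(x,\cdot)$ is a contraction of $B_x$ into its interior. Let $y(x)$ be its fixed point.

The map $F$ is only of class $C^1$, but it enters \eqref{eq:sys1}, \eqref{eq:sys2} and $\Phi$ only through the constants $F_Q$. Written in the unknowns $\sigma_Qw_Q$, $\lambda$ and $z$, that system has coefficients that are smooth in $(x,y)$ on the open set $|y-F(x)|<\delta_x$, and it is uniquely solvable there. So its solution and $\Phi$ are smooth, and $y(x)$ is smooth by the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All functions on $U$ are now composed with the map $y$ of Lemma~\ref{lem:fixed}. Near a given point of $M$, the sections $\phi_Q$ are parallel, the quantities $F_Q$, $G_{QQ'}$ and $h_Q$ are constant, and $T_Q$ vanishes identically for the cells that do not contain the image of the point. By the definition of $G_{QQ'}$:
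\[\langle\phi_Q,\phi_{Q'}\rangle=F_Q\cdot F_{Q'}-G_{QQ'}-\tfrac12\big(\kappa+|F_Q|^2\big)-\tfrac12\big(\kappa+|F_{Q'}|^2\big).\]
Set $\mu^*=2\lambda+\sum_QT_Q(\kappa+|F_Q|^2)$. We expand $\langle\phi,\phi\rangle$ and $\langle\dd\phi,\dd\phi\rangle$ by means of \eqref{eq:sys1}. Using \eqref{eq:fixed} and the definition of $w_Q$, we find:
\begin{align}
\label{eq:id0}-\kappa&=|\mu y|^2+\langle z,z\rangle+2\sum_QT_Qw_Q-\mu\mu^*,\\
\label{eq:id1}g&=|\dd(\mu y)|^2+\langle\dd z,\dd z\rangle+2\sum_Q\dd T_Q\,\dd w_Q-\dd\mu\,\dd\mu^*.
\end{align}
Let $v_\gamma$ be equal to $v_Q$ wherever $y$ lies in a cell $Q$ of type $\gamma$. There $T_Q=\sigma_Q^2v_\gamma$ and $w_Q=\eta h_Q^2v_\gamma$, so that:
\[T_Qw_Q=\eta(r_\gamma v_\gamma)^2,\qquad\dd T_Q\,\dd w_Q=\eta\big[\dd(r_\gamma v_\gamma)^2-v_\gamma^2\dd r_\gamma^2\big].\]
Since $\Lambda(z)=0$ we have $z_\infty=0$, and so \eqref{eq:isom} and Lemma~\ref{lem:transfer} apply to $z$. Write $\rho_c=\rho(s_c)$ and $\omega_c=|\dd(\mathbf p(s_c))|^2$, and define a smooth map $Z$ by:
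\[\mu Z=\Big(\mu y,\;Y_\infty,\;(\rho_cq^c)_c,\;\big(\sqrt{2\eta}\,r_\gamma v_\gamma\big)_\gamma\Big).\]
Equation \eqref{eq:id0} says that $\mu^*=\kappa/\mu+\mu|Z|^2$. Equation \eqref{eq:id1} says that:
\[g=|\dd(\mu Z)|^2-\dd\mu\,\dd\mu^*-\sum_c(q^c)^2\omega_c-2\eta\sum_\gamma v_\gamma^2\dd r_\gamma^2.\]
Substituting the value of $\mu^*$ gives $|\dd(\mu Z)|^2-\dd\mu\,\dd\mu^*=\mu^2|\dd Z|^2+\kappa\,\dd\mu^2/\mu^2$. Hence $g=\mu^2\hat g+\kappa\,\dd\mu^2/\mu^2$, where, with $\hat q^c=q^c/\mu$ and $\hat v_\gamma=v_\gamma/\mu$:
\begin{multline*}
\hat g=|\dd y|^2+|\dd(Y_\infty/\mu)|^2+\sum_c\big[\dd(\rho_c\hat q^c)^2-(\hat q^c)^2\omega_c\big]\\
+2\eta\sum_\gamma\big[\dd(r_\gamma\hat v_\gamma)^2-\hat v_\gamma^2\dd r_\gamma^2\big].
\end{multline*}

We now realize $\hat g$. Since $z=o(1)$ and $\mu=1+o(1)$, for small $\delta$ we have $\frac34<\mu<\frac54$, $|\hat q^c|\le a(y_0)$ and $|\hat v_\gamma|\le2C_3$. Apply Lemma~\ref{lem:twist} to the functions $a\rho_c$, $a\zeta(s_c)$ and $\hat q^c/a$. By \eqref{eq:zeta} and \eqref{eq:Thetac}, the term of color $c$ in $\hat g$ equals $|\dd W_c|^2-\Theta_c$. Apply the same lemma to $r_\gamma$, $r_\gamma^{1+\ii}$ and $\hat v_\gamma/(2C_3)$. After rescaling, the term of type $\gamma$, including its factor $2\eta$, equals $|\dd W_\gamma|^2-152\,\eta C_3^2\,\dd r_\gamma^2$. Therefore:
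\begin{multline*}
\hat g=\tfrac13|\dd y|^2+|\dd(Y_\infty/\mu)|^2+\sum_c|\dd W_c|^2+\sum_\gamma|\dd W_\gamma|^2\\
+\Big(\tfrac13|\dd y|^2-\sum_c\Theta_c\Big)+\Big(\tfrac13|\dd y|^2-152\,\eta C_3^2\sum_\gamma\dd r_\gamma^2\Big).
\end{multline*}
We require that $456\,\eta C_3^2\le\epsilon_0$, a condition that depends only on $n$. By Lemmas~\ref{lem:planes} and \ref{lem:cells}, the last two terms are then $O(n)$-realizable. The map $Y_\infty/\mu$ has $N+4n+2$ coordinates, and $y$, the $W_c$ and the $W_\gamma$ have $O(n)$ coordinates in all. Thus $\hat g=|\dd X|^2$ for a smooth map $X:M\to\R^{N+O(n)}$, and \eqref{eq:main} holds. The coordinates of $X$ include nonzero constant multiples of all the coordinates of $Z$.

It remains to see that $X$ is an embedding. We claim that, near each point of $M$, the vector $\phi/\mu$ is a smooth function of $Z$ in a parallel trivialization. Indeed, $Z$ contains $y$. Locally the states of the gates depend only on $y$, because by \eqref{eq:control} they are constant near the boundaries of the collars. Next, $T_Q/\mu$ is $\sigma_Q(y)/h_Q$ times $r_\gamma\hat v_\gamma$. Finally, $z/\mu$ is recovered from $Y_\infty/\mu$ and the $\rho_c\hat q^c$, since $z_\infty=0$ and the linear map that follows \eqref{eq:isom} is injective. The claim now follows from \eqref{eq:sys1}. The neighborhoods on which it holds can be chosen before $\delta$.

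The subspace $\dd\phi(T_xM)$ is positive definite and orthogonal to $\phi(x)\ne0$, so the projectivization of $\phi$ is an immersion. By the claim, $Z$ is an immersion, and it is injective on neighborhoods that do not depend on $\delta$. If $Z(x)=Z(x')$, then $B_x$ meets $B_{x'}$, so the distance from $x$ to $x'$ is $o(1)$ and hence $x=x'$. Moreover $y:M\to U$ is proper, being close to $F$. Thus $Z$ and $X$ are embeddings. If $g$ is complete, then $y_{K-1}-f$ is bounded and $X$ is proper.
\end{proof}

\section{Conformal and isometric embeddings}\label{sec:appl}

Developments of type $(N,0)$ arise from conformal immersions. Let $\varphi$ be a conformal immersion of an open subset of $(M,g)$ into $S^N$, and write $g=e^{2u}|\dd\varphi|^2$. Then $e^u(\varphi,1)$ takes values in the light cone of $\R^{N+1,1}$ and induces $g$. It is the only lift of $\varphi$ to the future light cone that does so. Consequently, composing $\varphi$ with a M\"obius transformation changes the lift by the corresponding Lorentz transformation.

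\begin{cor}\label{cor:conf}
Let $(M,g)$ be a Riemannian $n$-manifold. Assume that its universal covering has a conformal immersion into $S^N$ that is equivariant under a representation of $\pi_1(M)$ in the M\"obius group. Then $M$ has a smooth proper conformal embedding into $\R^{N+1+Cn}$.
\end{cor}
\begin{proof}
After a conformal change we may assume that $g$ is complete. The lift to the light cone is equivariant, so it is a development of type $(N+1,0)$ of $(M,g)$. By Theorem~\ref{thm:main}, $g=\mu^2|\dd X|^2$ for a proper embedding $X$.
\end{proof}

\begin{teo}\label{thm:confflat}
Every conformally flat manifold of dimension $n\ge3$, compact or not, has a smooth proper conformal embedding into a Euclidean space of dimension $O(n)$.
\end{teo}
\begin{proof}
By Liouville's theorem, the developing map of the universal covering into $S^n$ is equivariant \cite{KuiperConf}. Apply Corollary~\ref{cor:conf} with $N=n$.
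\end{proof}

Developments of type $(N,1)$ arise from the fundamental equations of submanifolds of hyperbolic space.

\begin{teo}\label{thm:GCR}
Let $(M,g)$ be a Riemannian $n$-manifold. Let $E^\perp$ be a Riemannian vector bundle of rank $N-n$ over $M$ with a compatible connection $\nabla^\perp$, and let $\mathrm{II}$ be a symmetric $2$-tensor with values in $E^\perp$. Assume that these data satisfy the Gauss, Codazzi and Ricci equations for ambient curvature $-1$. Then $M$ has a smooth isometric embedding into $\HH^{N+Cn+1}$, which is proper if $g$ is complete.
\end{teo}
\begin{proof}
Let $E$ be the orthogonal sum $TM\oplus E^\perp\oplus\R\phi$, with $\langle\phi,\phi\rangle=-1$. Denote by $A_\xi$ the shape operators of $\mathrm{II}$, and define a compatible connection on $E$ by:
\[\dd_vw=\nabla_vw+\mathrm{II}(v,w)+g(v,w)\phi,\qquad\dd_v\xi=\nabla^\perp_v\xi-A_\xi v,\qquad\dd_v\phi=v.\]
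The three equations say precisely that this connection is flat (see \cite{DT}). So $\phi$ is a development of type $(N,1)$. By \eqref{eq:main}, the map $(X,1/\mu)$ is an isometric embedding into the upper half-space model.
\end{proof}

\begin{cor}\label{cor:eucl}
Under the hypotheses of Theorem~\ref{thm:GCR}, the manifold $M$ has a smooth isometric embedding into $\R^{3(N+Cn)+1}$, which is proper if $g$ is complete.
\end{cor}
\begin{proof}
Let $L=N+Cn$ and $R=(\mu^2-\frac14)^{1/2}$. For $\epsilon>0$, the map with components $X/2$ and $\epsilon Re^{\ii X_j/\epsilon}$, $1\le j\le L$, induces $\mu^2|\dd X|^2+\epsilon^2L\,\dd R^2$. Since $\frac34<\mu<\frac54$, for small $\epsilon$ the difference $\dd\mu^2/\mu^2-\epsilon^2L\,\dd R^2$ is a positive function of $\mu$ times $\dd\mu^2$. It is therefore induced by one more coordinate.
\end{proof}

\begin{example}[manifolds of constant curvature]
Let $M$ be any $n$-manifold of constant sectional curvature $c$. After rescaling, $c\ge-1$. The hypotheses of Theorem~\ref{thm:GCR} hold with $N=n+1$, a trivial line bundle $E^\perp$ and $\mathrm{II}=\sqrt{1+c}\;g$. Thus $M$ has a smooth isometric embedding into a Euclidean space of dimension $O(n)$, and a proper one if $M$ is complete. This applies to hyperbolic manifolds with cusps, to those with infinitely generated fundamental group, and to incomplete ones whose holonomy is not discrete.
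\end{example}

\begin{rem}\label{rem:sharp}
The cost $Cn$ cannot be replaced by a quantity that is $o(n)$. By a theorem of Moore \cite{Moore}, a compact conformally flat $n$-dimensional submanifold of $\R^{n+p}$ has no homology in the degrees strictly between $p$ and $n-p$. So the flat torus needs conformal codimension at least $(n-1)/2$, although $N=n$ in Corollary~\ref{cor:conf}. A closed hyperbolic $n$-manifold satisfies the hypotheses of Theorem~\ref{thm:GCR} with $N=n$, but by a theorem of O'Neill \cite{ONeill} it has no isometric immersion into $\HH^{2n-1}$. Finally, by a theorem of Cartan (see \cite{DT}), no open subset of $\HH^n$ immerses isometrically in $\R^{2n-2}$.
\end{rem}

\end{document}
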